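\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\SSphere{{\mathbb S}}
\def\Ric{{\rm Ric}}
\def\tr{{\rm tr}}
\def\dist{{\rm dist}}
\def\divg{{\rm div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{On the topology of conformally flat manifolds with nonnegative $\sigma_k$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study complete conformal metrics on $\SSphere^n\setminus\Lambda$ whose Schouten tensor lies in the closed cone $\bar\Gamma_k$, $2\le k<n/2$. We prove the optimal bound for the covering dimension of an arbitrary closed set $\Lambda$. This extends a result of J.~Li, Liu and Ma for smooth submanifolds. For closed locally conformally flat manifolds with Schouten tensor in $\Gamma_k$, we obtain the optimal vanishing range of the homotopy groups and, when $k\ge (n-\sqrt n)/2$, a classification up to finite covers.
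\end{abstract}

\tableofcontents

\section{Introduction}

A problem going back to Schoen and Yau \cite{SY} is to determine how the curvature of a complete conformal metric on a domain of $\SSphere^n$ restricts the complement $\Lambda$ of that domain. Through the developing map, this is also a problem about the topology of locally conformally flat manifolds. Schoen and Yau showed that positive scalar curvature forces the Hausdorff dimension of $\Lambda$ to be at most $\frac{n-2}{2}$, and deduced that a range of homotopy groups vanish. The products $\HH^{p+1}\times\SSphere^{n-p-1}$, which are conformal to $\SSphere^n\setminus\SSphere^p$, show that this range is optimal. See Izeki \cite{Izeki}, Nayatani \cite{Nayatani} and Ma and Qing \cite{MaQing} for later developments.

This paper concerns the fully nonlinear version of the problem. Let
\[
A_g=\frac1{n-2}\Big(\Ric_g-\frac{R_g}{2(n-1)}\,g\Big)
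\]
be the Schouten tensor of a metric $g$, and let $\lambda(A_g)$ be its vector of eigenvalues. Let $\sigma_j$ be the $j$-th elementary symmetric function and $\Gamma_k=\{\lambda\in\RR^n:\sigma_1(\lambda)>0,\ldots,\sigma_k(\lambda)>0\}$. All metrics are smooth, and $g_0$ is the round metric on $\SSphere^n$. Unless stated otherwise, $2\le k<n/2$.

For metrics with $\lambda(A_g)\in\Gamma_k$, the bound of Schoen and Yau was improved to $\frac{n-2k}{2}$ by Chang, Hang and Yang \cite{CHY} for $k=2$, and by Gonz\'alez \cite{Gonzalez05} and Guan, Lin and Wang \cite{GLW} for general $k$, under curvature bounds or cocompactness. See also \cite{LMQZ}. For a closed locally conformally flat manifold $M$ with $\lambda(A_g)\in\Gamma_k$, this gives
\begin{equation}\label{Eq:Old}
\pi_j(M)=0\quad\text{for }2\le j\le\lfloor n/2\rfloor+k-1 .
\end{equation}

When $k\ge2$, these results no longer match the product examples. The eigenvalues of the Schouten tensor of $\HH^{p+1}\times\SSphere^{n-p-1}$ form the vector $\frac12v_p$, where
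\[
v_p=(\underbrace{-1,\ldots,-1}_{p+1},\underbrace{1,\ldots,1}_{n-p-1}).
\]
Let $d_{k,n}$ be the largest zero of the polynomial in $d$ given by the coefficient of $t^k$ in $(1+t)^{\frac{n+d}2}(1-t)^{\frac{n-d}2}$, and put
\[
p_k(n)=\frac{n-2-d_{k,n}}{2}.
\]
Then (see \cite[Lemma 2.1]{LLM})
\begin{equation}\label{Eq:Model}
v_p\in\Gamma_k\iff p<p_k(n),\qquad v_p\in\bar\Gamma_k\iff p\le p_k(n).
\end{equation}
In particular $0<p_k(n)\le\frac{n-2}2$. We have $d_{2,n}=\sqrt n$ and $d_{3,n}=\sqrt{3n-2}$. For fixed $k$, the gap between $\frac{n-2k}{2}$ and $p_k(n)$ is of order $\sqrt n$.

The threshold $p_k(n)$ has been reached in two situations. Guan, Lin and Wang \cite{GLW} used the Bochner formula to show that Betti numbers of closed manifolds vanish beyond the range \eqref{Eq:Old}, for instance for $\frac{n-\sqrt n}2\le j\le\frac{n+\sqrt n}2$ when $k=2$. This gives no information on homotopy groups. Recently, addressing a conjecture of Espinal and Gonz\'alez \cite{EG}, J.~Li, Liu and Ma \cite{LLM} proved that $p\le p_k(n)$ if $\Lambda$ is a smooth closed $p$-dimensional submanifold and $\sigma_k(\lambda(A_g))$ is a positive constant. Their proof uses Fermi coordinates, so it does not apply to rough sets such as limit sets of Kleinian groups.

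We show that the products give the exact answer for every closed set. Throughout, $\dim$ denotes the covering (topological) dimension.

\begin{theorem}\label{Thm:Main}
Let $2\le k<n/2$ and let $\Lambda$ be a closed proper subset of $\SSphere^n$. Suppose that $\Omega=\SSphere^n\setminus\Lambda$ carries a complete metric $g$, conformal to $g_0$, with $\lambda(A_g)\in\bar\Gamma_k$. Then
\[
\dim\Lambda\le p_k(n).
\]
Moreover, $\Omega$ is connected and $\pi_j(\Omega)=0$ for $1\le j\le n-2-\lfloor p_k(n)\rfloor$.
\end{theorem}

\begin{theorem}\label{Thm:Closed}
Let $2\le k<n/2$ and $q=\lceil p_k(n)\rceil+1$. Let $(M^n,g)$ be a closed connected locally conformally flat manifold with $\lambda(A_g)\in\Gamma_k$. Then
\[
\pi_j(M)=0\quad\text{for }2\le j\le n-q=\Big\lfloor\frac{n+d_{k,n}}2\Big\rfloor .
\]
Moreover, a finite cover $M'$ of $M$ is the boundary of a compact orientable aspherical $(n+1)$-manifold built from handles of index at most $q-1$. In particular, $H_j(M';\ZZ)=0$ for $q\le j\le n-q$, and $\pi_1(M)$ has virtual cohomological dimension at most $q-1$.
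\end{theorem}

\begin{corollary}\label{Cor:Class}
In Theorem \ref{Thm:Closed}, suppose that $k\ge\frac{n-\sqrt n}2$. Then a finite cover of $M$ is diffeomorphic to $\SSphere^n$ or to a connected sum of copies of $\SSphere^1\times\SSphere^{n-1}$.
\end{corollary}

\begin{remark}
These statements are optimal. For Theorem \ref{Thm:Main}, take $\Lambda=\SSphere^p$ with $p=\lfloor p_k(n)\rfloor$. For Theorem \ref{Thm:Closed}, take the product of $\SSphere^{n-q+1}$ with a closed hyperbolic $(q-1)$-manifold (a circle if $q=2$). If $k<\frac{n-\sqrt n}2$, the product of $\SSphere^{n-2}$ with a closed hyperbolic surface has $\lambda(A_g)\in\Gamma_k$, so Corollary \ref{Cor:Class} fails.
\end{remark}

\begin{remark}
Theorem \ref{Thm:Main} assumes no regularity of $\Lambda$, no equation and no curvature bound beyond the cone condition. It concerns the covering dimension only; we make no new claim about the Hausdorff dimension. The Hausdorff bound gives Corollary \ref{Cor:Class} when $n-2k\le2$ (see \cite{Izeki,GLW}), whereas our range is $n-2k\le\sqrt n$. All the connected sums in the corollary occur, by \cite{GLW}.
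\end{remark}

The cone enters our proofs only through a family of linear inequalities. For an integer $2\le q\le n-1$ and $\tau\in(0,1)$, consider the condition
\begin{equation}\label{Eq:C}
\frac1q\,\tr_EA_g+\frac{\tau}{n-q}\,\tr_{E^\perp}A_g\ge0\quad\text{for every tangent $q$-plane }E .
\end{equation}
Averaging over $E$ shows that \eqref{Eq:C} implies $R_g\ge0$. By Lemma \ref{Lem:Cone}, \eqref{Eq:C} follows from $\lambda(A_g)\in\bar\Gamma_k$ whenever $v_{q-1}\notin\bar\Gamma_k$, and the same is true for general convex cones. Theorems \ref{Thm:GP} and \ref{Thm:Handle} below are stated under \eqref{Eq:C}.

From the work of Y.Y.~Li, Nguyen and Wang \cite{LNW} on the $\sigma_k$-Nirenberg problem, we take the idea that admissibility alone yields Caccioppoli inequalities with a weight $e^{s\psi}$, $s$ large, where $g=e^{-2\psi}g_0$ (see also \cite{Han,Gonzalez06}). Our argument also resembles theirs in that we let the M\"obius group act on the metric, and extract topological information on the ball which parametrizes this action from the first and second moments of a concentrating measure. In \cite{LNW} the moments lead to a degree formula. Here we prove a directional Caccioppoli inequality with the sharp constant and turn it into a lower bound for a variance, which controls a Morse index on the ball.

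To be more precise, let $\HH$ be the unit ball of $\RR^{n+1}$ with its hyperbolic metric $g_\HH$. Let $D$ be its covariant derivative and $\rho(y)=\dist_\HH(0,y)$. For $y\in\HH$ and $x\in\SSphere^n$, let
\[
P_y(x)=\frac{1-|y|^2}{|x-y|^2},\qquad g_y=P_y^2\,g_0 .
\]
The metrics $g_y$ are the images of $g_0$ under M\"obius transformations. If $g=w^{-2}g_0$, then $g=(wP_y)^{-2}g_y$. For a continuous function $w\ge0$ on $\SSphere^n$ with $w\not\equiv0$, and for $s>0$, we set
\begin{equation}\label{Eq:Phi}
\Phi(y)=\frac1{s+n}\ln\int_{\SSphere^n}(wP_y)^s\,dv_{g_y}=\frac1{s+n}\ln\int_{\SSphere^n}w^sP_y^{s+n}\,dv_{g_0}.
\end{equation}
Our main new estimate is the following partial convexity of $\Phi$. We write $D^Q\Phi$ for the component of $D\Phi$ in a subspace $Q$.

\begin{theorem}\label{Thm:Convex}
Let $2\le q\le n-1$ and $\tau\in(0,1)$. There exists $s=s(n,q,\tau)>0$ with the following property. Let $w\ge0$, $w\not\equiv 0$, be continuous on $\SSphere^n$ and smooth on $\{w>0\}$, and suppose that $g=w^{-2}g_0$ satisfies \eqref{Eq:C} on $\{w>0\}$. Then $\Phi$ is smooth,
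\begin{equation}\label{Eq:Bounds}
|D\Phi|\le1,\qquad|D^2\Phi|+|D^3\Phi|\le C(n,s),
\end{equation}
and, with $c=q(1-\tau)/4$,
\begin{equation}\label{Eq:Convex}
\tr_QD^2\Phi\ge c-|D^Q\Phi|^2\quad\text{for all }y\in\HH\text{ and all $q$-planes }Q\subset T_y\HH .
\end{equation}
\end{theorem}

Completeness is used only through the next lemma, which allows us to recognize points of $\Omega$ from the growth of $\Phi$.

\begin{lemma}\label{Lem:Complete}
Let $n\ge4$, let $\Lambda$ be a closed proper subset of $\SSphere^n$, and let $g=w^{-2}g_0$ be a complete metric on $\Omega=\SSphere^n\setminus\Lambda$ with $R_g\ge0$.
\begin{enumerate}[(a)]
\item Setting $w=0$ on $\Lambda$ gives a continuous function on $\SSphere^n$.
\item Let $s>0$ and $x\in\SSphere^n$. If there are constants $\gamma\in(0,1)$ and $C$ such that $\Phi\ge\gamma\rho-C$ on the geodesic ray from $0$ to $x$, then $x\in\Omega$.
\end{enumerate}
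\end{lemma}

Part (a) is known (see \cite{CHY,MaQing}), and the last step in the proof of (b) follows \cite{MaQing}. Integrals of powers of $P_y$, and the formula for their Hessians, are familiar from \cite{Nayatani,BCG}. The passage from partial convexity to handle decompositions goes back to Sha \cite{Sha} and Wu \cite{Wu}. The function $\Phi$ may be regarded as a smooth substitute for the envelopes of horospheres which Epstein attached to a conformal metric (see \cite{EGM}).

The paper is arranged as follows. In Section \ref{Sec:GP} we show that low-dimensional complexes can be pushed off $\Lambda$, taking Theorem \ref{Thm:Convex} and Lemma \ref{Lem:Complete} for granted. Lemma \ref{Lem:Complete} is proved in Section \ref{Sec:Complete} and Theorem \ref{Thm:Convex} in Section \ref{Sec:Integral}. Section \ref{Sec:Proofs} contains the proofs of Theorems \ref{Thm:Main} and \ref{Thm:Closed} and of Corollary \ref{Cor:Class}. An algebraic lemma is left to the appendix.

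\section{A general position result}\label{Sec:GP}

The following statement is the form in which we prove Theorem \ref{Thm:Main}.

\begin{theorem}\label{Thm:GP}
Let $n\ge4$, $2\le q\le n-1$ and $\tau\in(0,1)$. Let $\Lambda$ be a closed proper subset of $\SSphere^n$, and suppose that $\Omega=\SSphere^n\setminus\Lambda$ carries a complete conformal metric satisfying \eqref{Eq:C}. Then every continuous map from a finite simplicial complex of dimension at most $n+1-q$ into $\SSphere^n$ is a uniform limit of continuous maps into $\Omega$. Consequently, $\Omega$ is $(n-q)$-connected and $\dim\Lambda\le q-2$.
\end{theorem}

We will lift the map to $\HH$ and move it so that $\Phi$ increases at a definite rate. By Lemma \ref{Lem:Complete}, the limit lands in $\Omega$. Since $\Phi$ may be very negative near $\Lambda$, this motion could carry the map far from its initial position. To prevent this, we add a convex term to $\Phi$ and then remove it slowly.

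Write the metric as $w^{-2}g_0$, extend $w$ by zero, and fix $s$ as in Theorem \ref{Thm:Convex}. Let $h=\ln\cosh\rho$. Then
\[
\rho-\ln2\le h\le\rho,\qquad h\ge0,\qquad|Dh|\le1,\qquad D^2h=g_\HH-dh\otimes dh .
\]
For $\theta\in[0,2]$, put $\Phi_\theta=\Phi+\theta h$. The first three derivatives of $\Phi_\theta$ are bounded uniformly in $\theta$. We call a map on a simplicial complex piecewise smooth if it is continuous, and smooth on each closed simplex.

\begin{lemma}[Deformation]\label{Lem:Step}
There exist $r,\gamma\in(0,1)$, depending only on $n$, $q$ and $\tau$, with the following property. Let $\theta\in[0,2]$, let $L$ be a finite simplicial complex of dimension at most $n+1-q$, and let $y:L\to\HH$ be piecewise smooth. Then there is a piecewise smooth map $y':L\to\HH$ such that
\[
\dist_\HH(y,y')=r\quad\text{and}\quad\Phi_\theta(y')\ge\Phi_\theta(y)+\gamma r\quad\text{on }L .
\]
\end{lemma}

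\begin{proof}
Let $Q$ be a $q$-plane and $b=|D^Q\Phi_\theta|$. Then $|D^Q\Phi|^2\le|D^Q\Phi|\le\theta+b$ and $\tr_QD^2h\ge q-1\ge1$. By \eqref{Eq:Convex},
\[
\tr_QD^2\Phi_\theta\ge c-(\theta+b)+\theta\ge\frac c2-\frac{b^2}{2c}.
\]
Put $K=\frac1{2c}$ and $S=D^2\Phi_\theta+K\,d\Phi_\theta\otimes d\Phi_\theta$. Then $\tr_QS\ge c/2$ for every $Q$. Hence at least $n+2-q$ eigenvalues of $S$ are greater than $\kappa:=\frac c{4q}$.

Fix a smooth function $\beta$ on $\RR$ which vanishes on $(-\infty,\kappa]$ and is positive on $(\kappa,\infty)$. Then $T=\beta(S)$ is a smooth field of nonnegative symmetric endomorphisms of the tangent spaces of $\HH$. Its rank is at least $n+2-q$ everywhere, and
\begin{equation}\label{Eq:Image}
S(v,v)\ge\kappa|v|^2\quad\text{for $v$ in the image of }T .
\end{equation}
Identify each tangent space with $\RR^{n+1}$ by means of a global orthonormal frame. For $a\in\RR^{n+1}$, define the vector field
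\[
v_a=T(D\Phi_\theta+a).
\]

We claim that for almost every $a$, $v_a$ has no zero on $y(L)$. Let $\Delta$ be an open simplex of $L$. Near each point of $\Delta$, we can select $n+2-q$ rows of $T\circ y$ which are linearly independent. The corresponding components of $v_a(y(\xi))$ define a submersion of $(\xi,a)$. Its zero set is a manifold of dimension
\[
\dim\Delta+(n+1)-(n+2-q)\le n,
\]
so its projection to the space of parameters $a$ has measure zero. Countably many such sets contain all the bad parameters, and the claim follows.

For $r\in(0,1)$ to be chosen, take such an $a$ with $|a|\le\kappa r/8$. Put $e=v_a/|v_a|$ along $y$, and $y'=\exp_y(re)$. This map is piecewise smooth. Since $T\ge0$,
\[
\langle D\Phi_\theta,v_a\rangle=\langle D\Phi_\theta+a,T(D\Phi_\theta+a)\rangle-\langle a,v_a\rangle\ge-\frac{\kappa r}8|v_a| .
\]
The function $f=e^{K\Phi_\theta}$ satisfies $Df=KfD\Phi_\theta$ and $D^2f=KfS$. Taylor's formula along the geodesic from $y$ to $y'$, together with \eqref{Eq:Image} and \eqref{Eq:Bounds}, gives
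\[
\frac{f(y')}{f(y)}\ge1-\frac{K\kappa r^2}8+\frac{K\kappa r^2}2-Cr^3\ge1+\frac{K\kappa r^2}8
\]
if $r=r(n,q,\tau)$ is small. It remains to choose $\gamma\in(0,1)$ with $K\gamma r\le\ln(1+K\kappa r^2/8)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:GP}]
Let $\varphi:L\to\SSphere^n$ be a map as in the statement. By approximation, we may assume that it is piecewise smooth. In Step 1, $C$ denotes constants which may depend on $w$, but not on $R$ or $i$.

\medskip\noindent{\it Step 1:} We construct a map $\varphi_R:L\to\SSphere^n$ close to $\varphi$.

For large $R$, let $y_0=\tanh(R/2)\,\varphi$, so that $\rho(y_0)=R$. Put
\[
\theta_0=2,\qquad\theta_{i+1}=\max\Big\{0,\ \theta_i-\frac{\gamma r}{2(R+(i+1)r)}\Big\}.
\]
The harmonic series diverges, so $\theta_i=0$ for all $i$ larger than some $i_0$. Let $y_{i+1}$ be obtained from $y_i$ by Lemma \ref{Lem:Step} with $\theta=\theta_i$. Since $h(y_{i+1})\le R+(i+1)r$,
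\[
\Phi_{\theta_{i+1}}(y_{i+1})=\Phi_{\theta_i}(y_{i+1})-(\theta_i-\theta_{i+1})h(y_{i+1})\ge\Phi_{\theta_i}(y_i)+\frac{\gamma r}2 .
\]
By \eqref{Eq:Bounds}, $|\Phi|\le\rho+C$. Thus $\Phi_2(y_0)\ge R-C$, and $\Phi_\theta\le3\rho+C$ for $\theta\in[0,2]$. It follows that
\[
3\rho(y_i)\ge R+\frac{\gamma r}2\,i-C .
\]
A hyperbolic segment of length $r$ starting at $y$ has Euclidean length at most $Ce^{-\rho(y)}$. Therefore $|y_{i+1}-y_i|\le Ce^{-R/3}e^{-\gamma ri/6}$. The maps $y_i$ converge uniformly, in the Euclidean sense, to a continuous map $\varphi_R:L\to\SSphere^n$, and
\[
|\varphi_R-\varphi|\le Ce^{-R/3}.
\]

\medskip\noindent{\it Step 2:} We show that $\varphi_R(L)\subset\Omega$.

Fix a point of $L$. We denote its images under $y_i$ again by $y_i$, and its image under $\varphi_R$ by $x$. For $i>i_0$ we have $\Phi(y_{i+1})\ge\Phi(y_i)+\gamma r$. As $\Phi$ is $1$-Lipschitz,
\[
\gamma r|i-j|\le\dist_\HH(y_i,y_j)\le r|i-j|\quad\text{for }i,j>i_0 .
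\]
So $(y_i)$ is a quasi-geodesic ray converging to $x$. By the stability of quasi-geodesics in $\HH$ (see \cite[Chapter III.H]{BH}), every point $y$ of the geodesic ray from $0$ to $x$ lies within a bounded distance of some $y_i$ with $i>i_0$. Then $\rho(y)\le ri+C'$ and $\Phi(y)\ge\gamma ri-C'$, with $C'$ independent of $y$. Lemma \ref{Lem:Complete}(b) gives $x\in\Omega$. Letting $R\to\infty$ proves the first assertion of the theorem.

\medskip\noindent{\it Step 3:} We derive the topological consequences.

Let $U\supset\Omega$ be open, and let $\varphi:(L,L_0)\to(U,\Omega)$ be a map of a finite simplicial pair with $\dim L\le n+1-q$. If $\varphi':L\to\Omega$ is sufficiently close to $\varphi$, the homotopy from $\varphi$ to $\varphi'$ along shortest arcs is a homotopy of maps of pairs into $(U,\Omega)$.

Take $U=\SSphere^n$ and $0\le j\le n-q$. A map $\SSphere^j\to\Omega$ extends to a map of the $(j+1)$-disc into $\SSphere^n$. By the above, it is null-homotopic in $\Omega$. Hence $\Omega$ is $(n-q)$-connected.

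Next take $U=\SSphere^n\setminus\Lambda'$, where $\Lambda'$ is any closed subset of $\Lambda$. Every class in $H_{n+1-q}(U,\Omega;\ZZ)$ is carried by a finite simplicial pair of dimension at most $n+1-q$, so this group vanishes. Alexander duality \cite[Section 6.2]{Spanier} gives, in \v Cech cohomology,
\[
\check H^{q-1}(\Lambda,\Lambda';\ZZ)\cong H_{n+1-q}(\SSphere^n\setminus\Lambda',\SSphere^n\setminus\Lambda;\ZZ)=0 .
\]
Thus $\check H^{q-2}(\Lambda;\ZZ)\to\check H^{q-2}(\Lambda';\ZZ)$ is onto for every closed $\Lambda'\subset\Lambda$. For a compact metric space of finite dimension, this property is equivalent to $\dim\Lambda\le q-2$, by Alexandrov's theorem \cite[Chapter VIII]{HW}.
\end{proof}

\section{Proof of Lemma \ref{Lem:Complete}}\label{Sec:Complete}

\begin{proof}
In stereographic coordinates $z\in\RR^n$, write $g=\hat w^{-2}|dz|^2$, so that $\hat w=\frac12(1+|z|^2)w$. The condition $R_g\ge0$ reads
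\begin{equation}\label{Eq:Scal}
\Delta\hat w\ge\frac n2\,\frac{|\nabla\hat w|^2}{\hat w},\quad\text{or equivalently}\quad\Delta\big(\hat w^{-\frac{n-2}2}\big)\le0 .
\end{equation}

\medskip\noindent{\it Proof of (a).} Place the pole of the projection in $\Omega$, so that $\Lambda$ is a compact subset of $\RR^n$. Let $B_g(z,t)$ denote geodesic balls of $g$. By completeness, the $g$-neighborhood of radius $1$ of a compact subset of $\Omega$ is relatively compact in $\Omega$. Hence, for each $\varepsilon>0$, the ball $B_g(z,1)$ lies in $\{0<\dist(\cdot,\Lambda)<\varepsilon\}$ once $z$ is close enough to $\Lambda$. Its Lebesgue measure $|B_g(z,1)|$ therefore tends to $0$ as $z\to\Lambda$. So it is enough to show that, for $z$ close to $\Lambda$,
\begin{equation}\label{Eq:Moser}
\hat w(z)^n\le C(n)\,|B_g(z,1)| .
\end{equation}

We use Moser iteration. Let $\chi=\frac n{n-2}$, and for $j\ge0$ let
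\[
m_j=n(\chi^j-1),\qquad B_j=B_g\big(z,\tfrac12+2^{-j-1}\big).
\]
Note that $m_{j+1}=\chi(m_j+2)$. Let $\eta_j$ be a Lipschitz function which equals $1$ on $B_{j+1}$, vanishes outside $B_j$, and has $g$-gradient of length at most $2^{j+2}$. Its Euclidean gradient satisfies $|\nabla\eta_j|\le2^{j+2}/\hat w$. By \eqref{Eq:Scal}, $f=\hat w^{(m_j+2)/2}$ is subharmonic, so
\[
\int|\nabla(\eta_jf)|^2\,dz\le\int f^2|\nabla\eta_j|^2\,dz\le4^{j+2}\int_{B_j}\hat w^{m_j}\,dz .
\]
Put $Y_j=\big(\int_{B_j}\hat w^{m_j}\,dz\big)^{\chi^{-j}}$. The Sobolev inequality gives $Y_{j+1}\le(C4^j)^{\chi^{-j}}Y_j$, and so $Y_j\le CY_0$ for all $j$. Since $Y_0=|B_g(z,1)|$ and $\liminf Y_j\ge\hat w(z)^n$, we obtain \eqref{Eq:Moser}.

\medskip\noindent{\it Proof of (b).} Now choose the stereographic coordinates so that $x$ is the origin. Let $u=\hat w^{-\frac{n-2}2}$, with $u=+\infty$ on $\Lambda$. By (a) and \eqref{Eq:Scal}, each truncation $\min\{u,j\}$ is superharmonic in $\RR^n$. Hence $u$ is a positive superharmonic function in $\RR^n$, and in particular it is locally integrable.

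Let $\mathcal M(t)=\max_{|z|\le t}\hat w>0$. Comparing $u$ with a multiple of $|z|^{2-n}$ in $\{|z|>t\}$, we find
\begin{equation}\label{Eq:Quad}
\hat w(z)\le\mathcal M(t)\,|z|^2/t^2\quad\text{for }|z|\ge t .
\end{equation}
Let $y$ be the point of the ray from $0$ to $x$ with $e^{-\rho(y)}=t\in(0,1]$. Then $g_y=\big(\frac{2t}{|z|^2+t^2}\big)^2|dz|^2$. By \eqref{Eq:Quad},
\[
wP_y=\frac{2t\,\hat w(z)}{|z|^2+t^2}\le\frac{2\mathcal M(t)}t .
\]
Since $g_y$ has volume $|\SSphere^n|$, the hypothesis on $\Phi$ gives $t^{-\gamma(s+n)}\le C(\mathcal M(t)/t)^s$. Therefore
\begin{equation}\label{Eq:Lower}
\mathcal M(t)\ge t^{1-\gamma}/C\quad\text{for }0<t\le1 .
\end{equation}

If $|z|\le t$, the mean value inequality on the ball of radius $2t$ about $z$ shows that the average of $u$ over $\{|\cdot|<t\}$ is at most $2^nu(z)$. We choose $z$ with $\hat w(z)=\mathcal M(t)$. As $\hat w^{-1}=u^{\frac2{n-2}}$ and $n\ge4$, Jensen's inequality and \eqref{Eq:Lower} yield
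\[
t^{-n}\int_{|z|<t}\hat w^{-1}\,dz\le\frac C{\mathcal M(t)}\le Ct^{\gamma-1}.
\]
Summing over dyadic annuli, we get $\int_{|z|<1}\hat w^{-1}|z|^{1-n}\,dz<\infty$. Hence there is a unit vector $\omega$ with
\[
\int_0^1\hat w^{-1}(t\omega)\,dt<\infty .
\]
In particular, $t_0\omega\in\Omega$ for some $t_0\in(0,1)$. If $x$ belonged to $\Lambda$, the segment from $t_0\omega$ towards the origin would reach $\Lambda$ after a finite $g$-length. This is impossible since $g$ is complete.
\end{proof}

\section{Integral estimates and proof of Theorem \ref{Thm:Convex}}\label{Sec:Integral}

In this section $w$ is as in Theorem \ref{Thm:Convex}. The symbols $\nabla$, $\divg$ and $\Delta$ refer to $g_0$, and integrals are taken over $\{w>0\}$ with respect to $dv_{g_0}$. With $\psi=\ln w$, we have
\begin{equation}\label{Eq:Schouten}
A_g=\nabla^2\psi+d\psi\otimes d\psi-\frac12|\nabla\psi|^2g_0+\frac12g_0 .
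\end{equation}
Fix a $q$-dimensional subspace $Q\subset\RR^{n+1}$, and let $v_Q$ be the orthogonal projection of a vector $v$ to $Q$. This notation applies both to points of $\SSphere^n$ and to tangent vectors. We use the averages
\[
\langle f\rangle=\frac{\int w^sf}{\int w^s},\qquad m=\langle x_Q\rangle,\qquad V=\big\langle|x_Q-m|^2\big\rangle .
\]
Note that $\langle|x_Q|^2\rangle=V+|m|^2$ and $\langle x_Q\cdot(x_Q-m)\rangle=V$.

\subsection{Moment identities}

We first express the derivatives of $\Phi$ through $m$ and $V$. We identify $T_0\HH$ isometrically with $\RR^{n+1}$, so that a unit vector $e$ is the initial velocity of the geodesic $t\mapsto\tanh(t/2)\,e$.

\begin{lemma}\label{Lem:Moments}
The function $\Phi$ is smooth and satisfies \eqref{Eq:Bounds}. At the origin,
\begin{equation}\label{Eq:Hess}
D^Q\Phi=m,\qquad\tr_QD^2\Phi=(s+n+1)V+|m|^2-q .
\end{equation}
\end{lemma}

\begin{proof}
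For fixed $x$, the function $b(y)=\ln P_y(x)$ is the negative of a Busemann function. It satisfies
\[
|Db|=1,\qquad D^2b=db\otimes db-g_\HH .
\]
So its derivatives of each positive order are bounded uniformly in $x$ and $y$. Differentiating \eqref{Eq:Phi} under the integral sign gives \eqref{Eq:Bounds}. Along the geodesic above, $b=-\ln(\cosh t-x\cdot e\,\sinh t)$. Hence, at the origin, $b=0$ and $Db=x$, and therefore
\begin{align*}
D\Phi&=\langle x\rangle,\\
D^2\Phi&=\langle x\otimes x\rangle-g_\HH+(s+n)\big(\langle x\otimes x\rangle-\langle x\rangle\otimes\langle x\rangle\big).
\end{align*}
Taking the trace over $Q$ gives \eqref{Eq:Hess}.
\end{proof}

\subsection{A directional Caccioppoli inequality}

The next result is in the spirit of \cite[Section 4.2]{LNW}. We estimate only the derivatives in the directions of $Q$, and the value of the constant matters: we will use that $\frac{1+\tau}2<1$.

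\begin{proposition}[Caccioppoli inequality]\label{Prop:Cacc}
There exists $C=C(n,q,\tau)$ such that, for $s\ge9$, we have $\int w^s|\nabla\psi|^2<\infty$ and
\begin{equation}\label{Eq:Cacc}
s\,\big\langle|(\nabla\psi)_Q|^2\big\rangle\le\frac{q(1+\tau)}2+\frac C{\sqrt s}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\Pi$ be the symmetric endomorphism of $T_x\SSphere^n$ associated with the quadratic form $v\mapsto|v_Q|^2$. Then $0\le\Pi\le I$ and $\tr\,\Pi=q-|x_Q|^2$. We correct the trace by setting
\[
B=\Pi+\frac{|x_Q|^2}{n-q+|x_Q|^2}\,(I-\Pi).
\]
The tensor $B$ is smooth on $\SSphere^n$, and it satisfies $\Pi\le B\le I$ and $\tr\,B=q$. At each point it is therefore a convex combination of orthogonal projections of rank $q$. Put
\[
a=\frac1q\,B+\frac\tau{n-q}\,(I-B).
\]
By \eqref{Eq:C}, $a^{ij}(A_g)_{ij}\ge0$. Moreover,
\begin{equation}\label{Eq:a}
\tr\,a=1+\tau,\qquad a\ge\frac1q\,\Pi,\qquad a\ge\frac1C\,I,\qquad|\divg\,a|\le C .
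\end{equation}

For $\varepsilon>0$, let $\zeta=(w^s-\varepsilon)_+$. This function is Lipschitz, with compact support in $\{w>0\}$. On $\{\zeta>0\}$ we have $\nabla\zeta=sw^s\nabla\psi$, so
\[
a(\nabla\zeta,\nabla\psi)\ge s\,\zeta\,a(\nabla\psi,\nabla\psi).
\]
We multiply the inequality $a^{ij}(A_g)_{ij}\ge0$ by $\zeta$, insert \eqref{Eq:Schouten} and integrate by parts. Dropping the nonpositive term $-\frac{1+\tau}2|\nabla\psi|^2$, we obtain
\[
(s-1)\int\zeta\,a(\nabla\psi,\nabla\psi)\le\frac{1+\tau}2\int\zeta+\int\zeta\,|\divg\,a|\,|\nabla\psi| .
\]
By \eqref{Eq:a}, $|\divg\,a|\,|\nabla\psi|\le\sqrt s\,a(\nabla\psi,\nabla\psi)+C/\sqrt s$. Hence
\[
(s-1-\sqrt s)\int\zeta\,a(\nabla\psi,\nabla\psi)\le\Big(\frac{1+\tau}2+\frac C{\sqrt s}\Big)\int\zeta .
\]
Let $\varepsilon\to0$ by monotone convergence. The two lower bounds for $a$ in \eqref{Eq:a} give the two assertions.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Convex}}

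\begin{proof}
Let $F$ be a M\"obius transformation of the closed ball. It is an isometry of $\HH$, and $F^*g_{F(y)}=g_y$. By the first expression in \eqref{Eq:Phi}, the function associated with the metric $F^*g$ is $\Phi\circ F$. As $F^*g$ also satisfies the hypotheses of the theorem, it is enough to prove \eqref{Eq:Convex} at the origin.

We bound $V$ from below by the argument which proves the uncertainty principle. Let $\phi(x)=\frac12|x_Q-m|^2$ on $\SSphere^n$. Then
\[
\Delta\phi=q-|x_Q|^2-n\,x_Q\cdot(x_Q-m),\qquad\nabla\phi\cdot\nabla\psi=(x_Q-m)\cdot(\nabla\psi)_Q .
\]
We integrate $\divg\big((w^s-\varepsilon)_+\nabla\phi\big)$ and let $\varepsilon\to0$. The passage to the limit is justified because $w^s|\nabla\psi|$ is integrable, by Proposition \ref{Prop:Cacc}. This gives $\langle\Delta\phi\rangle=-s\langle\nabla\phi\cdot\nabla\psi\rangle$, and therefore
\[
q-|m|^2-(n+1)V\le\frac s2\,V+\frac s2\,\big\langle|(\nabla\psi)_Q|^2\big\rangle .
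\]
By \eqref{Eq:Cacc},
\[
(s+2n+2)V\ge Z:=2q-2|m|^2-\frac{q(1+\tau)}2-\frac C{\sqrt s}.
\]
Since $V\ge0$ and $Z\le2q$, it follows that $(s+n+1)V\ge Z-2q(n+1)/s$. Inserting this in \eqref{Eq:Hess}, we arrive at
\[
\tr_QD^2\Phi\ge\frac{q(1-\tau)}2-|D^Q\Phi|^2-\frac C{\sqrt s},
\]
with $C=C(n,q,\tau)$. Estimate \eqref{Eq:Convex} follows when $s$ is large.
\end{proof}

\section{Proofs of Theorems \ref{Thm:Main} and \ref{Thm:Closed}}\label{Sec:Proofs}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
Let $q=\lfloor p_k(n)\rfloor+2$. Since $n\ge5$, we have $2\le q\le n-1$. By \eqref{Eq:Model}, $v_{q-1}\notin\bar\Gamma_k$. Lemma \ref{Lem:Cone}(a) shows that \eqref{Eq:C} holds for some $\tau\in(0,1)$, and Theorem \ref{Thm:GP} gives the conclusion.
\end{proof}

To pass to manifolds, we use the Liouville theorem of Schoen and Yau \cite{SY}, in the general form established in \cite{LUY,ChodoshLi}: \emph{every conformal immersion into $\SSphere^n$ of a complete connected $n$-manifold with nonnegative scalar curvature, $n\ge3$, is injective.} Thus the developing map identifies the universal cover of a complete locally conformally flat manifold with $R_g\ge0$ with a domain of $\SSphere^n$.

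\begin{remark}
It follows from this and Theorem \ref{Thm:Main} that every complete connected locally conformally flat manifold $M$ with $\lambda(A_g)\in\bar\Gamma_k$, compact or not, has $\pi_j(M)=0$ for $2\le j\le n-2-\lfloor p_k(n)\rfloor$.
\end{remark}

For closed manifolds, $\Phi$ descends to an exhaustion function on a hyperbolic manifold, and this leads to the following result.

\begin{theorem}\label{Thm:Handle}
Let $n\ge4$, $2\le q\le n-1$ and $\tau\in(0,1)$. Let $(M^n,g)$ be a closed connected locally conformally flat manifold which satisfies \eqref{Eq:C} and has $R_g>0$. Then $\pi_j(M)=0$ for $2\le j\le n-q$. Moreover, a finite cover $M'$ of $M$ bounds a compact connected orientable manifold $X$ such that the interior of $X$ carries a complete hyperbolic metric, $\pi_1(X)\cong\pi_1(M')$, and $X$ is built from handles of index at most $q-1$.
\end{theorem}

\begin{proof}
Identify the universal cover of $M$ with a domain $\Omega\subset\SSphere^n$, and write the lifted metric as $w^{-2}g_0$. The statement on homotopy groups follows from Theorem \ref{Thm:GP}.

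The deck transformations extend to M\"obius transformations and form a finitely generated discrete group of isometries of $\HH$. By Selberg's lemma, it has a torsion-free, orientation-preserving subgroup $G$ of finite index. As $G$ acts properly discontinuously on $\Omega$, this domain is disjoint from the limit set of $G$. Hence $G$ acts freely and properly discontinuously on $\HH\cup\Omega$ (see \cite{Ratcliffe} for these facts). The quotient $X=(\HH\cup\Omega)/G$ is a smooth orientable manifold with boundary $M'=\Omega/G$, and $\pi_1(X)\cong G\cong\pi_1(M')$.

Extend $w$ by zero and define $\Phi$ with $s$ as in Theorem \ref{Thm:Convex}. The metric is $G$-invariant, so
\begin{equation}\label{Eq:Inv}
(wP_{F(y)})(F(x))=(wP_y)(x)\quad\text{and}\quad\Phi\circ F=\Phi\quad\text{for }F\in G .
\end{equation}

\medskip\noindent{\it Step 1:} We show that $X$ is compact. (Compare \cite{Izeki}.)

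Let $y\in\HH$, and let $x\in\Omega$ be a maximum point of $wP_y$. Applying \eqref{Eq:Schouten} with $g_y$ in place of $g_0$, we get $A_g\le\frac12g_y=\frac12(wP_y)^2g$ at $x$. Taking traces,
\begin{equation}\label{Eq:MaxLower}
n(n-1)\max_{\SSphere^n}(wP_y)^2\ge\min_MR_g>0 .
\end{equation}
Now let $(y_i)$ be a sequence in $\HH$, and let $x_i$ be a maximum point of $wP_{y_i}$. By \eqref{Eq:Inv} and the compactness of $M'$, we may apply elements of $G$ and pass to a subsequence so that $x_i\to x\in\Omega$ and $y_i$ converges to a point $y$ of the closed ball. If $y\in\SSphere^n\setminus\{x\}$, then $P_{y_i}(x_i)\to0$, contrary to \eqref{Eq:MaxLower}. So $y\in\HH\cup\Omega$, and $X$ is compact.

\medskip\noindent{\it Step 2:} We show that $\{\Phi\le T\}\subset X$ is diffeomorphic to $X$ for large $T$.

Use the half-space model $\{(z,t):z\in\RR^n,\ t>0\}$ near a point $z_0\in\Omega$, and write the lifted metric as $\hat w^{-2}|dz|^2$. Then $\hat w$ is continuous and $\hat w\le C(1+|z|^2)$. We have
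\[
J(z,t):=t^se^{(s+n)\Phi(z,t)}=t^s\int_{\RR^n}\hat w(\xi)^s\Big(\frac{2t}{|\xi-z|^2+t^2}\Big)^{s+n}d\xi .
\]
Substituting $\xi=z+t\eta$ and using dominated convergence, we see that $J$ tends to a positive multiple of $\hat w(z_0)^s$ as $(z,t)\to(z_0,0)$. Similarly, if $\partial$ is any of the coordinate derivatives, differentiating the kernel gives
\[
t\,\partial J=\int_{\RR^n}\hat w(z+t\eta)^s\,\mathcal K(\eta)\,d\eta,\qquad|\mathcal K(\eta)|\le C(1+|\eta|^2)^{-s-n}.
\]
Here $\int\mathcal K=0$, because $J$ is constant when $\hat w\equiv1$. Hence $t\,\partial J\to0$. We conclude that, as $(z,t)\to(z_0,0)$,
\[
\Phi\to+\infty\quad\text{and}\quad t\,\partial\Phi=-\frac s{s+n}\,\partial t+o(1).
\]
Thus, in a sufficiently thin collar of $\partial X$, the function $\Phi$ has positive derivative along the collar lines directed towards $\partial X$, and it tends to $+\infty$ there. For large $T$, the level set $\{\Phi=T\}$ is therefore a smooth graph in this collar, and the claim follows.

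\medskip\noindent{\it Step 3:} We apply Morse theory.

Perturb $\Phi$ slightly in $C^2$, in a compact subset of $\{\Phi<T\}$, to obtain a Morse function on $\{\Phi\le T\}$. At its critical points $|D\Phi|$ is small, so by \eqref{Eq:Convex} its Hessian has positive trace on every $q$-plane. Every critical point thus has index at most $q-1$, and this gives the required handle decomposition.
\end{proof}

\begin{remark}
On a locally conformally flat manifold, the curvature term in the Bochner formula for $q$-forms is positive exactly when \eqref{Eq:C} holds with $\tau=1$ and strict inequality. If $M$ is closed, this implies $R_g>0$ and \eqref{Eq:C} for some $\tau<1$. So Theorem \ref{Thm:Handle} applies whenever the Bochner argument gives $b_q(M)=0$ by strict positivity.
\end{remark}

\begin{proof}[Proof of Theorem \ref{Thm:Closed}]
We have $2\le q\le n-1$, and $v_{q-1}\notin\Gamma_k$ by \eqref{Eq:Model}. By Lemma \ref{Lem:Cone}(b), Theorem \ref{Thm:Handle} applies. The manifold $X$ is aspherical and has the homotopy type of a complex of dimension at most $q-1$. This gives the bound on the virtual cohomological dimension. The dual handles have index at least $n+2-q$, so $H_j(X,M';\ZZ)=0$ for $j\le n+1-q$. Hence $H_j(M';\ZZ)\cong H_j(X;\ZZ)=0$ for $q\le j\le n-q$.
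\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Class}]
Expanding $(1-t)^2(1+t)^{n-2}$, we find
\[
\sigma_j(v_1)=\binom nj\frac{(n-2j)^2-n}{n(n-1)}.
\]
So, for $k<n/2$, we have $v_1\notin\Gamma_k$ exactly when $k\ge\frac{n-\sqrt n}2$. In this case $0<p_k(n)\le1$ and $q=2$. A connected orientable manifold built from handles of index $0$ and $1$ is a ball or a boundary connected sum of copies of the product of $\SSphere^1$ with the $n$-disc. Its boundary is as stated.
\end{proof}

\appendix
\section{A lemma on convex cones}

\begin{lemma}\label{Lem:Cone}
Let $\Gamma\subset\RR^n$ be an open convex cone, invariant under permutations, with $\Gamma_n\subset\Gamma\subset\Gamma_1$. Let $2\le q\le n-1$. Then \eqref{Eq:C} holds for some $\tau\in(0,1)$ in each of the following cases:
\begin{enumerate}[(a)]
\item $\lambda(A_g)\in\bar\Gamma$ and $v_{q-1}\notin\bar\Gamma$;
\item the manifold is compact, $\lambda(A_g)\in\Gamma$ and $v_{q-1}\notin\Gamma$.
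\end{enumerate}
\end{lemma}

\begin{proof}
For $(\xi,\eta)\in\RR^2$, let $\iota(\xi,\eta)\in\RR^n$ have its first $q$ entries equal to $\xi$ and the others equal to $\eta$. Thus $v_{q-1}=\iota(-1,1)$. For a tangent $q$-plane $E$, put
\[
\xi_E=\frac1q\,\tr_EA_g,\qquad\eta_E=\frac1{n-q}\,\tr_{E^\perp}A_g .
\]
The diagonal of $A_g$ in an orthonormal basis adapted to $E$ is a convex combination of permutations of $\lambda(A_g)$. Averaging within the two blocks, we see that the same is true of $\iota(\xi_E,\eta_E)$.

In case (a), $(\xi_E,\eta_E)$ lies in the closed convex cone $\iota^{-1}(\bar\Gamma)$. This cone contains the positive quadrant and does not contain $(-1,1)$. By separation, there are $\alpha>\beta\ge0$ such that $\alpha\xi+\beta\eta\ge0$ on it. Adding a small multiple of the inequality $q\xi+(n-q)\eta\ge0$, we may assume that $\beta>0$. Then $\tau=\beta/\alpha$ works.

In case (b), the points $(\xi_E,\eta_E)$ form a compact subset of the open convex cone $\iota^{-1}(\Gamma)$. Separating this cone from $(-1,1)$, we find $\tau_0\in[0,1]$ such that $\xi+\tau_0\eta>0$ on it. By compactness, \eqref{Eq:C} holds for every $\tau\in(0,1)$ sufficiently close to $\tau_0$.
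\end{proof}

\end{document}
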